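\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\ze}{\zeta}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
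\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\pd}{\partial}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\DeclareMathOperator\Div{div}
\DeclareMathOperator\curl{curl}
\DeclareMathOperator\id{id}

\begin{document}

\title[Laminar Beltrami fields in the whole space]{Laminar and knotted Beltrami fields with a nonconstant proportionality factor in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Beltrami fields in the whole space, of class $C^k$ for any prescribed~$k$, whose proportionality factor has regular toroidal level sets that fill $\RR^3$ up to a set of arbitrarily small volume. These tori can be made to surround any locally finite link, so the fields need not have any continuous symmetry. If the factor is only asked to vary in a bounded set, the field can be taken with the optimal decay $1/|x|$. Thus the laminar flows that appear in the helical flow paradox do exist. We also show that the smooth Beltrami fields in~$\RR^3$ with a nonconstant factor form an open and dense subset of all smooth Beltrami fields.
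\end{abstract}
\maketitle

\section{Introduction}

This paper is about the solutions in the whole space $\RR^3$ of the system
\begin{equation}\label{Beltrami}
\curl u=fu\,,\qquad \Div u=0\,.
\end{equation}
They are called {\em Beltrami fields}, and $f$ is their proportionality factor. They are steady Euler flows with pressure $-\frac12|u|^2$, and they are the force-free fields of plasma physics. Taking the divergence of the first equation gives
\begin{equation}\label{firstint}
u\cdot\nabla f=0\,,
\end{equation}
so the vortex lines, that is, the integral curves of~$u$, lie on the level sets of~$f$.

For {\em strong}\/ Beltrami fields, whose factor is a nonzero constant, there is a rich global theory. Enciso and Peralta-Salas proved that they realize any locally finite link as a set of vortex lines~\cite{Annals}, and any finite link as a set of thin vortex tubes~\cite{Acta}. In the second case the field falls off as $1/|x|$. By a theorem of Nadirashvili~\cite{Nad}, no nontrivial Beltrami field is $o(1/|x|)$, whatever its factor.

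If $f$ is not constant, Eq.~\eqref{firstint} makes the flow laminar wherever $\nabla f\neq0$. Since a typical function is not constant, while a typical flow is expected to be chaotic, Morgulis, Yudovich and Zaslavsky~\cite{MYZ} spoke of a helical flow paradox. Enciso and Peralta-Salas~\cite{Rare} showed that $f$ must satisfy a differential equation, so an open and dense set of factors admits no solution, even locally. On the other hand, Clelland and Klotz~\cite{CK} showed that local analytic Beltrami fields depend on three functions of two variables, and the strong ones only on two. The local theory therefore leaves open the question behind the paradox: are there laminar Beltrami flows in the whole space, apart from those produced by a symmetry?

In all the solutions on $\RR^3$ that we know of, the regular level sets of $f$ are invariant, piece by piece, under a one-parameter group of isometries. This is the case for Abe's vortex rings~\cite{Abe1}; see also his rigidity theorem~\cite{Abe2}. The closest results without symmetry are those of Kaiser, Neudert and von Wahl~\cite{KNW} and the ``almost global'' fields of Enciso, Poyato and Soler~\cite{EPS}. The latter have any prescribed finite regularity and are defined outside a small ball. Their factor is transported from the boundary of the ball, so it does not vary on recurrent lines. Enciso, Luque and Peralta-Salas~\cite{ELP} obtained Lipschitz fields in toroidal domains with a piecewise constant factor.

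Our main result answers the question in the affirmative. By a {\em level torus}\/ of~$f$ we mean a connected component of a level set that is a torus and on which $\nabla f$ does not vanish. Links are always smooth.

\begin{theorem}\label{T.main}
Let $L\subset\RR^3$ be a locally finite link, $k\geq2$ an integer and $\de>0$. There is a solution of Eq.~\eqref{Beltrami} in $\RR^3$, with $u$ and $f$ of class $C^k$, such that:
\begin{enumerate}
\item Outside a set of volume less than $\de$, every point of $\RR^3$ lies on a level torus of $f$, and its vortex line is dense in that torus.
\item There is a $C^k$ diffeomorphism $\Phi$ of $\RR^3$ with $\|\Phi-\id\|_{C^k}<\de$ such that each component of $\Phi(L)$ is a periodic vortex line, along which $f$ has a transversally nondegenerate local maximum.
\end{enumerate}
\end{theorem}

Each component of $\Phi(L)$ is thus the axis of a family of nested level tori. A one-parameter group of isometries that preserves this family preserves its axis, which must then be a round circle. Hence there is no continuous symmetry, not even a local one, around a knotted component.

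Theorem~\ref{T.main} gives no bound at infinity. If the laminar region is bounded we obtain the optimal decay, and we can also prescribe the field approximately elsewhere.

\begin{theorem}\label{T.decay}
Let $L$ be a finite link in a bounded open set $U\subset\RR^3$, and let $\la\neq0$. Suppose that $\curl v=\la v$ near a compact, possibly empty, set $S\subset\RR^3\setminus U$ whose complement is connected. For any $k\geq2$ and $\de>0$ there is a solution of Eq.~\eqref{Beltrami} in $\RR^3$, with $u$ and $f$ of class $C^k$, that satisfies assertion~{\rm(1)} for the points of~$U$, assertion~{\rm(2)}, and
\[
f=\la\ \text{ outside }U\,,\qquad |u(x)|\leq\frac C{1+|x|}\,,\qquad \|u-v\|_{C^k(S)}<\de\,.
\]
\end{theorem}

We do not know whether these two theorems hold with $k=\infty$. If the level sets are not required to be compact, we can work with smooth fields. The next theorem says that, although the admissible factors are rare among functions, a nonconstant factor is the rule among global Beltrami fields.

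\begin{theorem}\label{T.dense}
Consider the space of smooth solutions $(u,f)$ of Eq.~\eqref{Beltrami} in~$\RR^3$ with $u\not\equiv0$, with the topology of $C^\infty$ convergence on compact sets. The solutions with nonconstant $f$ form an open and dense subset.
\end{theorem}

Theorems~\ref{T.main} and~\ref{T.decay} are related to Grad's conjecture~\cite{Grad} that magnetohydrostatic equilibria with nested tori must be symmetric. It was recently disproved by G\'omez-Serrano, Liehr and Taylor~\cite{GLT} and by Landreman~\cite{Landreman}, and there are counterexamples of any knot type due to Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas~\cite{EPP}. Those equilibria have nonconstant pressure, so they are not Beltrami fields. Sengupta, Bhattacharjee, Klotz and Brown~\cite{SBKB} have found explicit counterexamples that are strong Beltrami fields, and have announced others with a variable factor and closed lines. All these constructions take place in a solid torus. In the whole space one must also continue the solution past the last torus, into a region where the lines may be chaotic and the factor has to be constant.

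The proof of Theorems~\ref{T.main} and~\ref{T.decay} has three steps. To avoid resonances, all the tori in a given tube will have the same rotation number, as in~\cite{Lortz,GLT,EPP}. We take it of constant type, so that the small divisors cost one derivative, which is what one gains by inverting the curl. In Section~\ref{S.conj} we use this to write the first integral condition as a fixed point equation without loss of derivatives. Keeping the rotation number constant determines the profile of the factor, which has no reason to join a constant smoothly. In Section~\ref{S.tubes} we force it to do so, to any given order, by adjusting finitely many parameters in an external strong Beltrami field. In Section~\ref{S.proofs} we pack space with such tubes and cancel their interactions, using the following approximation theorem of Enciso and Peralta-Salas.

\begin{theorem}[{\cite[Theorem 8.3]{Acta}}]\label{T.Runge}
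Let $\la\neq0$, and let $\curl v=\la v$ near a compact set $S\subset\RR^3$ with connected complement. For any $m$, the field $v$ is a limit in $C^m(S)$ of solutions of the same equation in $\RR^3$ that are $O(1/|x|)$ at infinity.
\end{theorem}

Throughout the paper $s:=\max\{k+2,5\}$, so that $H^s\subset C^k\cap C^3$ in dimension three. We write $\|\cdot\|_m$ for the $H^m$ norm, $\DD$ for the unit disc and $J$ for the rotation of the plane by $\pi/2$.

\section{The first integral condition as a fixed point equation}
\label{S.conj}

Consider the solid tori $M_r:=\{(y,t)\in\RR^2\times\RR/\ell\ZZ:|y|\leq r\}$ with the flat metric, and put $M:=M_1$. The vector field
\[
D:=\pd_t+\om\,Jy\cdot\pd_y
\]
has every function of $|y|$ as a first integral. We assume that $\om\ell/2\pi$ is a quadratic irrational, so
\begin{equation}\label{type}
|n_1\om+2\pi n_2/\ell|\geq\frac c{1+|n_1|}\qquad\text{for all }(n_1,n_2)\in\ZZ^2\setminus\{0\}\,.
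\end{equation}
In this section we give a criterion for a perturbation of $D$ to be conjugate to $D$.

A field is {\em vertical}\/ if it has no $\pd_t$ component. The rotations in $y$ and the translations in $t$ form a torus of isometries of $M$, and we denote by $\Pi$ the average of a vertical field under this action. It has the form $a(|y|)Jy+b(|y|)y$, and we write $\Pi=\Pi_\te+\Pi_r$ accordingly. The two terms are the odd and even parts under a reflection in $y$, so $\Pi_\te$ and $\Pi_r$ are bounded on each $H^m(M)$. Lie derivatives are denoted by $\cL$, and $\nabla^2$ is the Hessian in all three variables.

\begin{lemma}\label{L.ops}
For each integer $m\geq0$, the operator $\cL_D^{-1}(1-\Pi)$ is bounded from $H^{m+1}(M)$ to $H^m(M)$. Moreover, there are operators $P$ and $Q$, independent of $m$ and commuting with the torus action, such that $P:H^m\to H^{m+2}$ and $Q:H^1\to H^m$ are bounded and
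\begin{equation}\label{PQ}
\xi=Q\xi+P\nabla^2\xi
\end{equation}
for every vertical field $\xi\in H^2(M)$.
\end{lemma}

\begin{proof}
The torus acts unitarily on $H^m(M)$. On the subspace corresponding to the character $(n_1,n_2)$, $\cL_D$ is multiplication by $i(n_1\om+2\pi n_2/\ell)$. Multiplication by $in_1$ is the generator of rotations, a first order differential operator. The first claim then follows from~\eqref{type}.

Given $g\in H^m(M,\RR^3)$, let $\cS g$ be the function $\psi$ of mean zero that minimizes $\|\nabla\psi-g\|_0$. By the regularity theory of the Neumann problem, $\cS:H^m\to H^{m+1}$ is bounded. Clearly $\cS\nabla\psi=\psi-\langle\psi\rangle$, where brackets denote the mean. On tensors with two lower indices and vertical values, define $P$ by applying $\cS$ in each lower index. Then~\eqref{PQ} holds with the finite rank operator $Q\xi:=\langle\xi\rangle+\cS\langle\nabla\xi\rangle$. Both operators are equivariant because the torus acts by isometries with constant differential.
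\end{proof}

Let $\xi\in H^s(M)$ be a small vertical field and $K(y,t):=(y+\xi(y,t),t)$. Let $w$ be a vertical field of class $H^{s+1}$ near $K(M)$. We want to make
\begin{equation}\label{E}
E:=K^*(D+w)-D=(\nabla K)^{-1}(w\circ K-\cL_D\xi)
\end{equation}
vanish. Solving $\cL_D\xi=w\circ K$ by iteration would lose a derivative at each step. Instead we use the pullback of the flat connection, $\Ga:=(\nabla K)^{-1}\nabla^2\xi$, and set
\begin{equation}\label{ZR}
Z(\xi):=Q\xi+P\Ga\,,\qquad R(\xi,w):=Q(E+\cL_D\xi)+P\,K^*(\nabla^2w)\,.
\end{equation}
Here $K^*(\nabla^2w)_{ab}=(\nabla K)^{-1}(\nabla^2w\circ K)(\pd_aK,\pd_bK)$. This tensor belongs to $H^{s-1}$, so $R\in H^{s+1}$ has one more derivative than $\xi$. By~\eqref{PQ},
\begin{equation}\label{Zquad}
\|Z(\xi)-\xi\|_s\leq C\|\xi\|_s^2\,.
\end{equation}
The idea of differentiating a conjugacy equation so that Schauder's theorem applies to rotation numbers of constant type is due to Herman~\cite{Herman}. A paradifferential method with the same purpose appears in~\cite{AS}.

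\begin{proposition}\label{P.conj}
There is $c_0>0$ with the following property. Suppose that $\mu\,K^*(D+w)$ is divergence-free on $M$ for some function $\mu$, that $\|\xi\|_s+\|\mu-1\|_{C^2}\leq c_0$, and that
\begin{equation}\label{fixed}
Z=\cL_D^{-1}(1-\Pi)R\,,\qquad \Pi_\te R=0\,.
\end{equation}
Then $K^*(D+w)=D$.
\end{proposition}

\begin{proof}
Put $V:=D+E$. Differentiating $(\nabla K)V=(D+w)\circ K$ twice and using $\nabla^2D=0$, one gets
\[
\pd_a\pd_bV+(V\cdot\nabla)\Ga_{ab}-(\Ga_{ab}\cdot\nabla)V+\Ga_{ac}\,\pd_bV^c+\Ga_{bc}\,\pd_aV^c=K^*(\nabla^2w)_{ab}\,,
\]
that is, $\nabla^2E+\cL_E\Ga+\cL_D\Ga=K^*(\nabla^2w)$. We apply $P$ and use that $\cL_D$ commutes with $P$ and $Q$. This gives $E+P\cL_E\Ga+\cL_DZ=R$, so~\eqref{fixed} implies
\[
E+P\cL_E\Ga=\Pi_rR\,.
\]
The flux of $\mu V$ through each torus $\{|y|=r\}$ is zero and $D$ is tangent to these tori, so $\Pi_r(\mu E)=0$. Therefore
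\[
E=-(1-\Pi_r)P\cL_E\Ga+\Pi_r\big((1-\mu)E\big)\,.
\]
Thus $\|E\|_2\leq C(\|\Ga\|_{C^1}+\|\mu-1\|_{C^2})\|E\|_2$, and $E=0$ if $c_0$ is small.
\end{proof}

\section{Laminar tubes}
\label{S.tubes}

In this section $\la$ is any real number, possibly zero. With $f=\la+\vp$, the first equation in~\eqref{Beltrami} reads $(\curl-\la)u=\vp u$. We look for $\vp$ supported in a thin tube.

\subsection{The Green operator}

Let $G_\la$ be the convolution with $\cos(\la|x|)/4\pi|x|$, so that $-(\De+\la^2)G_\la=1$. Define
\[
\cG_0:=\curl G_0\,,\qquad \cG_\la:=(\curl+\la)G_\la+\la^{-1}\nabla\Div(G_\la-G_0)\quad(\la\neq0)\,.
\]
Since $\De(G_\la-G_0)=-\la^2G_\la$, every compactly supported field $j$ satisfies
\begin{equation}\label{Green}
\Div\cG_\la j=0\,,\qquad(\curl-\la)\cG_\la j=j+\nabla\Div G_0j\,,
\end{equation}
and $\cG_\la j=O(1/|x|)$ at infinity. Locally, $\cG_\la$ gains one derivative in Sobolev spaces and $\cG_\la':=\cG_\la-\cG_0$ gains two. For bounded $x$ and $\la$, the kernel of $\cG'_\la$ satisfies
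\begin{equation}\label{kernel}
|\cG'_\la(x)|+|x|\,|\nabla\cG'_\la(x)|\leq C|\la|/|x|\,.
\end{equation}

Fix a ball $B$, and let $\ka$ be a diffeomorphism of $\RR^3$ that is the identity outside~$B$, with $d:=\|\ka-\id\|_s$ small. We will use the standard estimates~\cite{EM,IKT}
\begin{equation}\label{comp}
\|g\circ\ka^{\pm1}\|_m\leq C\|g\|_m\,,\qquad\|g\circ\ka^{\pm1}-g\|_m\leq Cd\,\|g\|_{m+1}\qquad(0\leq m\leq s)\,,
\end{equation}
valid on $B$ and on $\RR^3$. As in the work of Ebin and Marsden~\cite{EM}, the loss of a derivative in the second estimate disappears when one conjugates an elliptic operator by $\ka$.

\begin{lemma}\label{L.conjG}
If $j\in H^s$ is supported in $B$ and $|\al|\leq2$, then
\[
\big\|\big(\pd^\al\cG_\la(j\circ\ka^{-1})\big)\circ\ka-\pd^\al\cG_\la j\big\|_{H^{s-1}(B)}\leq Cd\,\|j\|_s\,.
\]
\end{lemma}

\begin{proof}
For an operator $T$, write $T^\ka g:=(T(g\circ\ka^{-1}))\circ\ka$. If $T$ is bounded on $H^m$ and $H^{m+1}$, with $m<s$, then~\eqref{comp} gives
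\begin{equation}\label{lossy}
\|T^\ka g-Tg\|_m\leq Cd\,\|g\|_{m+1}\,.
\end{equation}
This settles the case $|\al|\leq1$ and the contribution of $\cG_\la'$. It remains to consider the operators $T\pd_c$ with $T=\pd_a\pd_bG_0$, which is bounded on every $H^m(\RR^3)$.

By the chain rule, $\pd_c^\ka-\pd_c:H^m\to H^{m-1}$ has norm at most $Cd$ for $1\leq m\leq s$. So it suffices to estimate $T^\ka g-Tg$, where $g:=\pd^\ka_cj$. Both $g$ and $T^\ka g$ are bounded in $H^{s-1}$ by $C\|j\|_s$. Comparing the equations $-\De^\ka T^\ka g=\pd_a^\ka\pd_b^\ka g$ and $-\De Tg=\pd_a\pd_bg$, we find
\[
\|\De(T^\ka g-Tg)\|_{s-3}\leq Cd\,\|j\|_s\,.
\]
Together with~\eqref{lossy} for $m=0$, this proves the lemma.
\end{proof}

\subsection{Approximate solutions}

Let $\ga:\RR/\ell\ZZ\to\RR^3$ be a smooth knot parametrized by arc length. Take a positive orthonormal frame $(e_1,e_2,\ga')$ along it such that $\tau:=e_1'\cdot e_2$ is constant. As $\tau$ can be changed by multiples of $2\pi/\ell$, we may assume $\tau\neq\la/2$. In the coordinates $x=\ga(t)+z_1e_1+z_2e_2$, a field $u=q_1e_1+q_2e_2+a\ga'$ satisfies
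\begin{equation}\label{normalized}
\frac u{u\cdot\nabla t}=\pd_t+\Big(\frac{1-\varkappa\cdot z}{a}\,q-\tau Jz\Big)\cdot\pd_z\,,\qquad \varkappa_i:=\ga''\cdot e_i\,.
\end{equation}
For $\eta>0$ we set
\[
A:=\begin{pmatrix}e^\eta&0\\0&e^{-\eta}\end{pmatrix},\qquad\om:=\frac{\la/2-\tau}{\cosh2\eta}\,.
\]
There are arbitrarily small $\eta$ for which $\om\ell/2\pi$ is a quadratic irrational, and we only use such values. The next lemma is a near-axis expansion in the spirit of Mercier~\cite{Mercier}. The sections of the tori will be slightly elliptic, and this is what lets harmonic terms act on the rotation number.

We say that a smooth field $u$ near $\ga$ is a {\em solution of order $n$}\/ if $\curl u-\la u$ and $\Div u$ are $O(|z|^n)$.

\begin{lemma}\label{L.formal}
For every $N\geq1$ there are smooth coordinates $x=Y(y,t)$ near $\ga$, given by a change of variables $z=Ay+O(|y|^2)$, and solutions $u^0,h^0_0,\dots,h^0_s$ of order~$N$ such that $u^0=\ga'$ on $\ga$, $h^0_n=O(|y|^{2n+1})$ and
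\[
Y^*\Big(\frac{u^0}{u^0\cdot\nabla t}\Big)=D+O(|y|^{N+1})\,.
\]
The term of degree $2n+1$ of $Y^*h^0_n$ is vertical, and its average is $|y|^{2n}Jy$.
\end{lemma}

\begin{proof}
If $(q,a)$ are homogeneous polynomials in $z$ of degree $n+1$, with coefficients smooth in $t$, the corresponding field has curl $(\pd_2a,-\pd_1a,\pd_1q_2-\pd_2q_1)$ and divergence $\pd_1q_1+\pd_2q_2$, up to $O(|z|^{n+1})$. Let $u$ be a solution of order $n$ and $e:=\curl u-\la u$. Since $\Div e=-\la\Div u=O(|z|^n)$, the term of degree $n$ of the normal part of $e$ is divergence-free in $z$, so it can be cancelled by a choice of $a$. The planar curl and divergence of $q$ can be prescribed freely. Hence a correction of degree $n+1$ turns $u$ into a solution of order $n+1$. We can still add to $q$ any multiple of
\[
J\nabla H_n\,,\qquad H_n(z):=\operatorname{Re}\,(z_1+iz_2)^{n+2}\,.
\]
In the variable $y=A^{-1}z$ this field is $J\nabla(H_n\circ A)$, as $\det A=1$. Since $z_1+iz_2=(y_1+iy_2)\cosh\eta+(y_1-iy_2)\sinh\eta$, for even $n$ we have
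\begin{equation}\label{control}
\Pi\, J\nabla(H_n\circ A)=(n+2)\binom{n+2}{n/2+1}(\cosh\eta\sinh\eta)^{n/2+1}\,|y|^nJy\neq0\,.
\end{equation}
The field with $q=J\nabla H_{2n}$ and $a=0$ is a solution of order $2n+1$. Normalizing it and correcting it up to order $N$ gives $h^0_n$.

To construct $u^0$ we start from the field $\ga'(t)$. It is divergence-free, and orthogonal to its curl because it is a multiple of $\nabla t$. So the correction of degree one must have a normal part $q$ with zero divergence and curl $\la$. By the definition of $\om$, we can take $q=(\tau J+\om AJA^{-1})z$. Then~\eqref{normalized} equals $D+O(|y|^2)$ in the variable $y=A^{-1}z$.

Suppose that $u$ is a solution of order $n\geq1$ and that~\eqref{normalized} equals $D+O(|y|^{n+1})$ in some coordinates of the required form. After correcting $u$ to order $n+1$, it becomes $D+W+O(|y|^{n+2})$, with $W$ vertical and homogeneous of degree $n+1$. The field $\xi:=\cL_D^{-1}(1-\Pi)W$ is smooth and homogeneous of the same degree, and the substitution $y\mapsto y+\xi$ replaces $W$ by $\Pi W$. This vanishes for odd $n$. For even~$n$ it has the form $|y|^n(c_1Jy+c_2y)$, and~\eqref{control} allows us to arrange $c_1=0$. The flux of $u$ through $\{|y|=r\}$ is then $2\pi\ell c_2r^{n+2}+O(r^{n+3})$. Since $\Div u=O(|y|^{n+1})$, it is also $O(r^{n+3})$. Hence $c_2=0$, which completes the induction.
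\end{proof}

Fix $\si\in(0,1)$. For small $\ep$ we set
\[
Y_\ep(y,t):=Y(\ep y,t)\,,\qquad\cN:=Y_\ep(M_{1+\si})\,.
\]
The parameters will be chosen in the order $\eta,N,\ep$. We write $a\lesssim b$ if $a\leq C\ep^{-p}b$, where $C$ is independent of $\ep$ and {\em the exponent $p$ depends only on $s$}. Such factors come from passing between the variables $x$ and $(y,t)$ in norms of order at most $s+2$, and from the normalization in~\eqref{exact} below. In particular $p$ is independent of~$N$.

A field $b$ on $\cN$ defines a vertical field on $M_{1+\si}$ by
\[
\La b:=\frac{Y_\ep^*b-(b\cdot\nabla t)D}{u^0\cdot\nabla t}\,,
\]
where scalars are composed with $Y_\ep$. If $u\cdot\nabla t>0$, then
\begin{equation}\label{w}
Y_\ep^*\Big(\frac u{u\cdot\nabla t}\Big)=D+w[u]\,,\qquad w[u]:=\frac{u^0\cdot\nabla t}{u\cdot\nabla t}\,\La u\,.
\end{equation}

We next replace the approximate solutions by exact ones. By radial integration in $z$, a closed form of degree two or three that is $O(|z|^N)$ has a primitive that is $O(|z|^{N+1})$. So a solution $u$ of order $N$ becomes divergence-free after a correction $O(|z|^{N+1})$, and then $\curl u-\la u=\curl g$ with $g=O(|z|^{N+1})$. Let $\chi$ be a cutoff at scale $\ep$ that equals $1$ near $\cN$. By~\eqref{Green}, the field $u-\cG_\la\curl(\chi g)$ solves
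\begin{equation}\label{strong}
\curl v=\la v\,,\qquad\Div v=0
\end{equation}
near $\cN$. In this way we obtain solutions $v^0,h_0,\dots,h_s$ of~\eqref{strong} near $\cN$ with
\begin{equation}\label{exact}
\|v^0-u^0\|_{H^{s+2}(\cN)}+\|h_n-\ep^{-2n}h_n^0\|_{H^{s+2}(\cN)}\lesssim\ep^N\,.
\end{equation}
If $N$ is large in terms of $s$, Lemma~\ref{L.formal} gives, in $H^{s+1}(M_{1+\si})$,
\begin{equation}\label{Lah}
\La u^0=O(\ep^N)\,,\qquad\Pi_\te\La h_n=|y|^{2n}Jy+O(\ep)\,.
\end{equation}

\subsection{The effect of the factor on the rotation number}

Let $\cF$ be the space of radial functions in $H^s_0(\DD)$. We extend them by zero, so they belong to $H^s(\RR^2)$. For $F\in\cF$ put
\[
j_F:=(F\circ Y_\ep^{-1})\,u^0\,,\qquad V_F:=\frac{Jy}{|y|^2}\int_0^{|y|}F(r)\,r\,dr\,.
\]

\begin{lemma}\label{L.profile}
There is a constant $C_s$, depending only on $s$, such that for $\eta\leq1$ and all $F\in\cF$,
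\[
\|\Pi_\te\La\cG_\la j_F-V_F\|_{H^{s+1}(\DD)}\leq\big(C_s\eta+o(1)\big)\|F\|_s\qquad\text{as }\ep\to0\,.
\]
\end{lemma}

\begin{proof}
Assume $\|F\|_s=1$. Since $\Pi_\te$ includes an average in $t$, only derivatives in $y$ need to be estimated.

We have $\|\pd^\al j_F\|_0\leq C\ep^{1-|\al|}$ for $|\al|\leq s$. For $x\in\cN$, the integrals of $|x-x'|^{-1}$ and $|x-x'|^{-2}$ over $x'\in\cN$ are $O(\ep^2|\log\ep|)$ and $O(\ep)$. By~\eqref{kernel} and Schur's test, placing at most one derivative on the kernel,
\[
\|\pd^\al\cG_\la'j_F\|_{L^2(\cN)}\leq C\ep^{3-|\al|}|\log\ep|\qquad(|\al|\leq s+1)\,.
\]
In the variables $(y,t)$ each $y$-derivative carries a factor $\ep$, while the $L^2$ norm and the operator $\La$ each carry a factor $\ep^{-1}$. So the contribution of $\cG'_\la$ is $O(\ep|\log\ep|)$.

To deal with $\cG_0$, fix $t_0$ and use Euclidean coordinates with origin $\ga(t_0)$ and axes $e_1,e_2,\ga'$. For $X=(y,r)$, put
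\[
\Psi_\ep(X):=\ep^{-1}Y_\ep(y,t_0+\ep r)\,,\qquad\be_\ep(X):=\ep^{-1}(\cG_0j_F)(\ep\Psi_\ep(X))\,.
\]
As $\ep\to0$, $\Psi_\ep\to(Ay,r)$ in $C^\infty_{\rm loc}$, uniformly in $t_0$. The Biot--Savart formula reads
\[
\be_\ep(X)=\frac1{4\pi}\int_{|y'|<1,\ |r'|<\ell/2\ep}F(y')\,n_\ep(X')\times\frac{\Psi_\ep(X)-\Psi_\ep(X')}{|\Psi_\ep(X)-\Psi_\ep(X')|^3}\,dX'\,,
\]
where $n_\ep:=u^0(\ep\Psi_\ep)\det\nabla\Psi_\ep$ is bounded and tends to $(0,0,1)$ in $C^\infty_{\rm loc}$. Let $\Omega_i:=\{|y|<i,\,|r|<i\}$. Since $Y$ is an embedding, for $X\in\Omega_2$ the kernel is bounded by $C|X-X'|^{-2}$, which is integrable on the infinite cylinder. By dominated convergence, $\be_\ep\to\be_0$ in $L^2(\Omega_2\times\RR/\ell\ZZ,\,dX\,dt_0)$, uniformly in $F$. The limit is the planar Biot--Savart field
\[
\be_0=\big((J\nabla\De^{-1}(F\circ A^{-1}))(Ay),\,0\big)\,.
\]
In the variable $X$, the equation $-\De\cG_0j_F=\curl j_F$ is an elliptic equation for $\be_\ep$ whose right hand side is a first order operator applied to $F$. All its coefficients converge in $C^\infty(\Omega_2)$ to those of the equation for $\be_0$. Hence the interior estimate for the difference gives
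\[
\|\be_\ep-\be_0\|_{H^{s+1}(\Omega_1)}\leq C\|\be_\ep-\be_0\|_{L^2(\Omega_2)}+o(1)\,.
\]
Now $\La\cG_0j_F(y,t_0+\ep r)$ is obtained by applying to $\be_\ep$ a smooth matrix $(A^{-1},0)+O(\ep)$. Averaging over $t_0$ and $|r|<1$, we find that the $t$-average of $\La\cG_0j_F$ tends in $H^{s+1}(\DD)$, uniformly in $F$, to $J\nabla\psi$, where $\Div(A^{-2}\nabla\psi)=F$.

The map $F\mapsto J\nabla\psi$ is the Fourier multiplier $-iJ\vartheta/(\vartheta\cdot A^{-2}\vartheta)$. For $\eta=0$ it gives~$V_F$, and the two multipliers differ by at most $C\eta/|\vartheta|$. As $|\vartheta|^{-1}$ is locally integrable and $\widehat F$ is bounded, the lemma follows.
\end{proof}

Consider the linear map
\[
\cA(F,c):=\Pi_\te\La\Big(\cG_\la j_F+\sum_{n=0}^{s-1}c_nh_n\Big)
\]
from $\cF\times\RR^s$ to the space of fields $a(|y|)Jy$ in $H^{s+1}(\DD)$. By~\eqref{Lah} and Lemma~\ref{L.profile}, it is within $C_s\eta+o(1)$ of
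\[
\cA_0(F,c):=V_F+\sum_{n=0}^{s-1}c_n|y|^{2n}Jy\,.
\]
The planar curl maps the target space isomorphically onto the radial functions in $H^s(\DD)$, and $\curl\cA_0(F,c)=F+\sum(2n+2)c_n|y|^{2n}$. A radial function in $H^s(\DD)$ is, in a unique way, the sum of an element of $\cF$ and a polynomial in $|y|^2$ of degree less than $s$, namely its Taylor polynomial at $|y|^2=1$. So $\cA_0$ is an isomorphism. Therefore $\cA$ has a uniformly bounded inverse for small $\eta$ and $\ep$.

We use the remaining field $h_s$ to make the factor nonconstant. Let $F_0:=(1-|y|^2)^s\in\cF$. By~\eqref{Lah} there is a combination $h_*$ of $h_0,\dots,h_s$, with fixed coefficients, such that $\Pi_\te\La h_*=-V_{F_0}+O(\ep)$ on $M$. Then
\[
(F_*,c_*):=-\cA^{-1}\Pi_\te\La h_*
\]
is as close to $(F_0,0)$ as we wish. We now fix $\eta$ so small that, for small $\ep$, every $F\in\cF$ with $\|F-F_*\|_s\leq\ep$ satisfies
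\begin{equation}\label{monotone}
F''(0)<0\,,\qquad F'(r)<0\quad\text{for }0<r\leq1-\si\,.
\end{equation}

\subsection{Blocks}

We do not solve the nonlinear problem in each tube separately. We only record a fixed point formulation that tolerates small errors in the field.

\begin{definition}\label{D.block}
A {\em block}\/ with factor $\la$ consists of a smooth closed solid torus $\cN\subset\RR^3$, a number $\nu>0$, a nonempty closed bounded convex subset $\cB$ of a separable Hilbert space, and three maps, continuous for the weak topologies:
\begin{itemize}
\item a map $v$ from $\cB$ to a finite dimensional space of solutions of~\eqref{strong} near $\cN$;
\item a map $j$ from $\cB$ to the fields in $H^s(\RR^3)$ supported in $\cN$;
\item a map $\cT$ with values in $\cB$, defined on the pairs $(\ze,u)\in\cB\times H^{s+1}(\cN)$ with
\begin{equation}\label{domain}
\|u-v(\ze)-\cG_\la j(\ze)\|_{H^{s+1}(\cN)}\leq\nu\,.
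\end{equation}
\end{itemize}
We require that, whenever $\cT(\ze,u)=\ze$ and $\Div u=0$, one has $j(\ze)=\vp u$ for a function $\vp\in H^s$ supported in the interior of $\cN$ with $u\cdot\nabla\vp=0$. We then call $(u,\vp)$ a {\em solution}\/ of the block.
\end{definition}

\begin{proposition}\label{P.block}
Let $\ga$ be a knot, $\la\in\RR$ and $\si\in(0,1)$. Every neighborhood of $\ga$ contains a block with factor $\la$ whose solutions $(u,\vp)$ have the following properties:
\begin{enumerate}
\item A subset of $\cN$ of volume at least $(1-4\si)|\cN|$ is covered by level tori of $\vp$ in which every integral curve of $u$ is dense.
\item There is a diffeomorphism $\ka$, supported in the interior of $\cN$ and with $\|\ka-\id\|_{C^k}<\si$, such that $\ka(\ga)$ is a periodic orbit of $u$ and a transversally nondegenerate local maximum of $\vp$.
\end{enumerate}
\end{proposition}

\begin{proof}
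Put $\rho:=\ep^{N/2}$ and $\nu:=\rho^2$. Let $\cB$ be the set of
\[
\ze=(\xi,F,c,\bar u)\in H^s(M,\RR^2)\times\cF\times\RR^s\times H^{s+1}(\cN,\RR^3)
\]
such that
\[
\|\xi\|_s\leq\rho^{3/4}\,,\qquad\|(F,c)-\rho(F_*,c_*)\|\leq\ep\rho\,,\qquad\|\bar u-u^0\|_{s+1}\leq\rho^{3/4}\,.
\]
Using a fixed extension operator, we extend $\xi$ to a vertical field supported in $M_{1+\si/2}$. Then $K=\id+\xi$ is a diffeomorphism of $M_{1+\si}$, and $\ka:=Y_\ep\circ K\circ Y_\ep^{-1}$ extends by the identity to $\RR^3$, with $\|\ka-\id\|_s\lesssim\rho^{3/4}$. We set
\[
\vp:=F\circ Y_\ep^{-1}\circ\ka^{-1}\,,\quad j(\ze):=\vp\bar u\,,\quad h:=\rho h_*+\sum_{n<s}c_nh_n\,,\quad v(\ze):=v^0+h\,.
\]
With $R:=R(\xi,w[u])$ given by~\eqref{ZR} and~\eqref{w}, define $\cT(\ze,u):=(\tilde\xi,\tilde F,\tilde c,u)$, where
\[
\tilde\xi:=\cL_D^{-1}(1-\Pi)R+\xi-Z(\xi)\,,\qquad(\tilde F,\tilde c):=(F,c)-\cA^{-1}\Pi_\te R\,.
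\]

Let us show that $\cT$ is well defined and takes values in $\cB$. The field $j(\ze)-j_F\circ\ka^{-1}=\vp\,(\bar u-u^0\circ\ka^{-1})$ has $H^s$ norm $\lesssim\rho^{7/4}$. So~\eqref{exact} and~\eqref{domain} give
\[
\|u-u^0-b\|_{H^{s+1}(\cN)}\lesssim\rho^{7/4}\,,\qquad b:=h+\cG_\la(j_F\circ\ka^{-1})\,.
\]
In particular $\|u-u^0\|_{s+1}\lesssim\rho$, and $w:=w[u]$ is defined. By~\eqref{w} and~\eqref{Lah}, $\|w-\La b\|_{s+1}\lesssim\rho^{7/4}$. We compare $w$ with
\[
w_1:=\La(h+\cG_\la j_F)\,,\qquad\|w_1\|_{s+1}\lesssim\rho\,.
\]
The derivatives of $\La b$ of order at most two are combinations of the functions $(\pd^\al b)\circ Y_\ep$, $|\al|\leq2$, with smooth coefficients of size $\lesssim1$. Also $Y_\ep\circ K=\ka\circ Y_\ep$. We apply Lemma~\ref{L.conjG} to $j_F$, and~\eqref{comp} to $h$ and to the coefficients, and obtain
\[
\|(\pd^\al w)\circ K-\pd^\al w_1\|_{H^{s-1}(M)}\lesssim\rho^{7/4}\qquad(|\al|\leq2)\,.
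\]
Since $H^{s-1}$ is an algebra, it follows from this and from~\eqref{E} that
\[
\|K^*(\nabla^2w)-\nabla^2w_1\|_{s-1}+\|E+\cL_D\xi-w_1\|_{s-1}\lesssim\rho^{3/2}\,.
\]
As $w_1=Qw_1+P\nabla^2w_1$, we arrive at the key estimate
\[
\|R-w_1\|_{H^{s+1}(M)}\lesssim\rho^{3/2}\,.
\]
By Lemma~\ref{L.ops} and~\eqref{Zquad}, $\|\tilde\xi\|_s\lesssim\rho$. Moreover $\Pi_\te w_1=\cA\big((F,c)-\rho(F_*,c_*)\big)$, so
\[
\|(\tilde F,\tilde c)-\rho(F_*,c_*)\|=\|\cA^{-1}\Pi_\te(R-w_1)\|\lesssim\rho^{3/2}\,.
\]
Let $p$ be the largest exponent implicit in these estimates, and fix $N>8(p+1)$. Then $\cT(\ze,u)\in\cB$ for all small $\ep$.

The weak topology is metrizable on bounded sets, so continuity can be checked on sequences. If $(\ze,u)$ converges weakly, then $\xi$, $F$, $\bar u$ and $u$ converge in $C^3$. Hence $j$, $Z$ and $R$ converge in $L^2$. They are bounded in $H^s$, $H^s$ and $H^{s+1}$ respectively, so they converge weakly in these spaces. Thus $v$, $j$ and $\cT$ are continuous.

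Finally, suppose that $\cT(\ze,u)=\ze$ and $\Div u=0$. Then $\bar u=u$ and~\eqref{fixed} holds. Put $X:=Y_\ep\circ K$. The field $\mu K^*(D+w)$ is divergence-free for
\[
\mu:=\ep^{-2}\det(\nabla X)\,(u\cdot\nabla t)\circ X\,,
\]
and $\|\mu-1\|_{C^2}=O(\ep)$ because $\det\nabla Y$ and $u^0\cdot\nabla t$ equal $1$ at $y=0$. By Proposition~\ref{P.conj}, $X^*u$ is a positive multiple of $D$ on $M$. Since $\vp\circ X=F(|y|)$ vanishes outside $M$, we have $u\cdot\nabla\vp=0$. Properties (1) and (2) now follow from~\eqref{monotone}, applied to $F/\rho$. Indeed, $X(M_{1-\si})$ occupies a fraction of $\cN$ that tends to $(1-\si)^2/(1+\si)^2>1-4\si$ as $\ep\to0$.
\end{proof}

\section{Proof of the theorems}
\label{S.proofs}

We first show that any family of disjoint blocks can be solved by a single global field, however close they are to each other.

\begin{proposition}\label{P.glue}
Let $\la\neq0$, and let $\cN_1,\cN_2,\dots$ be a locally finite family of pairwise disjoint blocks with factor $\la$. There are a field $u\in H^{s+1}_{\rm loc}(\RR^3)$, constants $a_i>0$ and functions $\vp_i$ such that $(u/a_i,\vp_i)$ is a solution of the $i$-th block and Eq.~\eqref{Beltrami} holds in $\RR^3$ with $f=\la+\sum_i\vp_i$.

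If the family is finite, and $S$ and $v$ are as in Theorem~\ref{T.Runge} with $S$ disjoint from the blocks, one can also achieve $u=O(1/|x|)$ and $\|u-v\|_{C^k(S)}<\de$.
\end{proposition}

\begin{proof}
If the family is infinite we put $S:=\emptyset$. Removing a smooth solid torus from a connected open set that contains it leaves that set connected. We claim that there are compact sets $S_i\supset S\cup\cN_1\cup\dots\cup\cN_{i-1}$, with connected complement and disjoint from $\cN_i$, which in the infinite case contain any given ball for all large $i$. In the finite case the union itself will do. Otherwise, given a closed ball, add to it the finitely many blocks that meet it, and then the bounded components of the complement. Each block is contained in the resulting compact set $\widehat B$ or is disjoint from it. So $\widehat B\cup\cN_1\cup\dots\cup\cN_{i-1}$ is admissible for large $i$, and it suffices to let the radius grow slowly with $i$.

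We label the data of the blocks with the index $i$. For $\ze_i\in\cB_i$, define a possibly discontinuous field by
\[
W_i:=\begin{cases}\cG_\la j_i(\ze_i)&\text{in }\cN_i\,,\\ \cG_\la j_i(\ze_i)+\la^{-1}\nabla\Div G_0\,j_i(\ze_i)&\text{outside }\cN_i\,.\end{cases}
\]
By~\eqref{Green}, it is divergence-free in $\cN_i$ and solves~\eqref{strong} outside $\cN_i$. On compact sets disjoint from $\cN_i$ it depends continuously on $\ze_i$ in every $C^m$ norm.

Let $u_0$ be a field given by Theorem~\ref{T.Runge} with $\|u_0-v\|_{C^k(S)}<\de/2$, or zero if $S$ is empty. We construct by induction fields
\[
u_i=u_{i-1}+a_iW_i+g_i
\]
depending on $(\ze_1,\dots,\ze_i)$. Here $g_i$ is a continuous map from $\cB_1\times\dots\times\cB_i$ to a finite dimensional space of global solutions of~\eqref{strong} that are $O(1/|x|)$. We require that, for all values of the parameters,
\begin{gather}
\|u_i/a_i-v_i(\ze_i)-W_i\|_{H^{s+1}(\cN_i)}\leq\nu_i/2\,,\label{ind1}\\
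\|u_i-u_{i-1}\|_{C^{s+1}(S_i)}\leq2^{-i-1}\de\,,\qquad\|u_i-u_{i-1}\|_{H^{s+1}(\cN_l)}\leq2^{-i}a_l\nu_l\quad(l<i)\,.\label{ind2}
\end{gather}
First choose $a_i$ so small that $a_iW_i$ satisfies~\eqref{ind2} with half the bounds. Consider the field that equals $a_iv_i(\ze_i)-u_{i-1}$ near $\cN_i$ and zero near $S_i$. It solves~\eqref{strong} near the set $\cN_i\cup S_i$, whose complement is connected. It depends continuously, in $C^{s+1}(\cN_i\cup S_i)$, on a parameter that ranges over a compact metrizable space. We apply Theorem~\ref{T.Runge} at finitely many values of the parameter and combine the results with a partition of unity on that space. This gives a map $g_i$ that approximates the field uniformly and as closely as we wish, so~\eqref{ind1} and~\eqref{ind2} hold.

For $\ze=(\ze_i)\in\prod_i\cB_i$, let $u(\ze)$ be the limit, or the last term, of the sequence $u_i$. By~\eqref{ind1} and~\eqref{ind2}, the pair $(\ze_i,u(\ze)/a_i)$ satisfies~\eqref{domain} in the $i$-th block. The restriction of $u(\ze)$ to $\cN_i$ is divergence-free, and it is weakly continuous in $\ze$ because the convergence is uniform. Therefore
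\[
\ze\mapsto\big(\cT_i(\ze_i,u(\ze)/a_i)\big)_i
\]
is a continuous map of the compact convex set $\prod_i\cB_i$ to itself. By the Schauder--Tychonoff theorem it has a fixed point.

At the fixed point, $a_ij_i=\vp_iu$ and $u\cdot\nabla\vp_i=0$. Hence $\Div j_i=0$, so $W_i=\cG_\la j_i$ in all of $\RR^3$. It follows from~\eqref{ind2} that $u\in H^{s+1}_{\rm loc}$, and from~\eqref{Green} that $\Div u=0$ and $(\curl-\la)u=\sum_i\vp_iu$. For a finite family, $u$ is a finite sum of fields that are $O(1/|x|)$, and the estimate on $S$ follows from~\eqref{ind2}.
\end{proof}

We also need to change the factor of a local solution slightly. Let $v$ solve~\eqref{strong} with factor zero near a closed solid torus or ball. There $v$ is a curl, and cutting off a vector potential gives a compactly supported divergence-free extension $\hat v$. By~\eqref{Green}, the field
\begin{equation}\label{vla}
v^\la:=v+\la\,\cG_\la\hat v
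\end{equation}
solves~\eqref{strong} with factor $\la$ near the same set, and $v^\la\to v$ in $C^\infty$ as $\la\to0$.

\begin{proof}[Proof of Theorems~\ref{T.main} and~\ref{T.decay}]
For Theorem~\ref{T.main} we take $U:=\RR^3$ and $\la:=1$. By Proposition~\ref{P.block}, with $\si<\de$, we can surround the components of $L$ by a locally finite family of disjoint blocks in $U$, with factor $\la$ and total volume less than $\de/2$. Let $O_1,O_2,\dots$ be the nonempty intersections of the rest of $U$ with the open cubes of the unit grid. There are finitely many if $U$ is bounded.

Fix $n$ and $\si\in(0,1)$ with $5\si<2^{-n-1}\de$. Let $\cN$ be a block {\em with factor zero}\/ around the unit circle, given by Proposition~\ref{P.block}. Define $v^{\la'}(\ze)$ by~\eqref{vla}, with a linear extension operator. By~\eqref{kernel},
\[
\|v^{\la'}(\ze)+\cG_{\la'}j(\ze)-v(\ze)-\cG_0j(\ze)\|_{H^{s+1}(\cN)}\leq C|\la'|
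\]
uniformly in $\ze$. So, replacing $v$ by $v^{\la'}$ and $\nu$ by $\nu/2$, we turn $\cN$ into a block with any sufficiently small factor $\la'$, and property~(1) of Proposition~\ref{P.block} still holds. A dilation by $r$ divides factors by $r$, and
\[
\cG_\la\big(r^{-1}j(\cdot/r)\big)=(\cG_{r\la}j)(\cdot/r)\,.
\]
Hence, for all small $r$ and all $x_0$, the solid torus $x_0+r\cN$ carries a block with factor~$\la$ that has property~(1).

These solid tori are all similar, so Vitali's covering theorem gives finitely many of them, pairwise disjoint and contained in $O_n$, that cover $O_n$ up to volume $\si$. For any solutions of these blocks, the level tori in property~(1) cover $O_n$ up to volume $5\si<2^{-n-1}\de$.

We do this for each $n$ and apply Proposition~\ref{P.glue} to all the blocks, including those around $L$. The resulting $u$ and $f$ are in $H^s_{\rm loc}\subset C^k$, and assertion~(1) holds in $U$. For assertion~(2), let $\Phi$ be the diffeomorphism $\ka$ in each block around $L$ and the identity elsewhere. If $U$ is bounded and $L$ is finite, the family of blocks is finite, which gives the remaining claims of Theorem~\ref{T.decay}.
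\end{proof}

The proof of Theorem~\ref{T.dense} involves no small divisors. As in the scheme of Grad and Rubin~\cite{GR} used in~\cite{KNW,EPS}, the factor is transported from a disc. The new point is that the lines through the disc are guided to infinity in both directions, so no boundary is needed.

\begin{proof}[Proof of Theorem~\ref{T.dense}]
Openness is obvious. For density we must approximate, on a closed ball $B$, a solution $v$ with constant factor $\la$. By~\eqref{vla} and Theorem~\ref{T.Runge}, we may assume that $\la\neq0$ and that $v$ is global and $O(1/|x|)$.

Let $r$ be the distance to the $x_3$ axis, $\be:=(1+\la^2)^{1/2}$ and $\chi:=J_0(\be r)\cosh x_3$, where $J_n$ are the Bessel functions. As $(\De+\la^2)\chi=0$, the Chandrasekhar--Kendall field~\cite{ChK}
\[
m:=(\curl+\la)\curl(\chi e_3)
\]
solves~\eqref{strong}. Its axial and radial components are $m_3=\be^2\chi$ and $m_r=-\be J_1(\be r)\sinh x_3$. Let $\cZ:=\{\be r\leq1\}$ and $\Sigma:=\{\be r<\frac12,\ x_3=0\}$. Suppose that
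\begin{equation}\label{guide}
|u-m|\leq\ep_0\cosh x_3\quad\text{in }\cZ\,,
\end{equation}
with $\ep_0$ a small constant. Then $u_3\geq c\cosh x_3$ and $|u|\leq Cu_3$ in $\cZ$. Along the integral curves of $u$ in $\cZ$ we have $dr/d|x_3|\leq C\ep_0$, and $dr/d|x_3|<0$ where $|x_3|\geq1$ and $\be r\geq\frac12$. So the curves through $\Sigma$ stay in the interior of $\cZ$ and are graphs over the whole axis.

Translate $v$ and $B$ far in the $x_1$ direction. Then $B$ is disjoint from $\cZ$, $|v|\leq\ep_0/2$ in~$\cZ$, and $m$ is as small as we wish in any given $C^n(B)$ norm, by the decay of the Bessel functions. For small $\te>0$, let $\cC$ be the set of divergence-free fields $j$ supported in $\cZ$ such that
\[
|j|\leq\te\cosh x_3\,,\qquad\int_{l<x_3<l+1}|j|\,dx\leq\te\quad\text{for all }l\in\ZZ\,.
\]
It is convex, compact and metrizable in the weak topology of $L^2_{\rm loc}$. For $j\in\cC$ put
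\[
\Theta(x):=\frac1{4\pi}\int\bigg(\frac{\cos(\la|x-x'|)}{|x-x'|}-\mathbf 1_{|x'|>1}\,\frac{\cos\big(\la(|x'|-x\cdot x'/|x'|)\big)}{|x'|}\bigg)\,j(x')\,dx'\,.
\]
The kernel is bounded by $C(1+|x|^2)/|x'|^2$ for $|x'|>2|x|+1$. So the integral converges, and the $L^1$ norm of $\Theta$ on the unit ball centered at $x$ is at most $C\te(1+|x|^2)$. The subtracted terms are plane waves, so $-(\De+\la^2)\Theta=j$ and $(\De+\la^2)\Div\Theta=0$. Hence
\[
b:=(\curl+\la)\Theta+\la^{-1}\nabla\Div\Theta
\]
satisfies $(\curl-\la)b=j$ and $\Div b=0$. By interior elliptic estimates for $\Theta$ and $\Div\Theta$, we have $|b|\leq C\te\cosh x_3$ in $\cZ$ and $\|b\|_{C^n(B)}\leq C\te$, and $b$ is locally log-Lipschitz, uniformly in $j$. In particular $b$ depends continuously on $j\in\cC$ in the topology of locally uniform convergence.

For small $\te$, the field $u:=v+m+b$ satisfies~\eqref{guide}. As in Yudovich's theory~\cite{Yud}, its local flow is unique, volume preserving and H\"older continuous, and depends continuously on $j$. Fix a nonzero $\vp_0\in C^\infty_c(\Sigma)$. Let $\vp$ extend $\vp_0$ as a constant along the integral curves through $\Sigma$, and by zero elsewhere. Then $\vp u$ and $|\vp|u$ are divergence-free, so the flux of $|\vp|u$ is the same through all horizontal planes. Since $|u|\leq Cu_3\leq C\cosh x_3$ in $\cZ$, we get $\vp u\in\cC$ if $\sup|\vp_0|$ is small compared to $\te$. The map $j\mapsto\vp u$ is continuous, so it has a fixed point. There $u$ solves Eq.~\eqref{Beltrami} with the nonconstant factor $f=\la+\vp$.

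On each slab $\{|x_3|<T\}$ the function $\vp$ is H\"older continuous. If $\vp\in C^{l,\al}_{\rm loc}$ there, then $u\in C^{l+1,\al}_{\rm loc}$ by elliptic regularity, and so $\vp\in C^{l+1,\al}_{\rm loc}$ by transport. Thus $u$ and $f$ are smooth. On $B$ we have $f=\la$, and $u-v=m+b$ is as small as we wish in~$C^n$.
\end{proof}

\section{Final remarks}

\subsection{The helical flow paradox}

Our results do not contradict~\cite{Rare}, since the factor is one of the unknowns and is never prescribed on an open set. They show that the local obstruction does not rule out global laminar flows. They also show that a nonconstant factor does not rule out chaos. There are strong Beltrami fields with horseshoes~\cite{EPR}, and horseshoes persist under small $C^1$ perturbations. Taking such a field as $v$ in Theorem~\ref{T.decay}, we get a decaying Beltrami field that is chaotic in one region and laminar in nearly all of another.

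\subsection{Smoothness of the factor}

Finite regularity enters the proof of Theorems~\ref{T.main} and~\ref{T.decay} through the operator $\cA$. We spend one parameter $c_n$ for each derivative of the factor that must vanish on the last torus, and the thickness of the tube depends on their number. The argument therefore gives no solution for $k=\infty$. Whether a smooth Beltrami field in $\RR^3$ can have a factor with a knotted level torus remains open.

\subsection{The exceptional set}

The factor in Theorem~\ref{T.main} is constant outside the blocks, on a set whose volume is small but positive. The approximation theorem gives no control of the field there, so we cannot let $\de$ tend to zero. We do not know whether the theorem holds with an exceptional set of measure zero.

\end{document}
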